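\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\bg}{\bar{g}}
\newcommand{\bX}{\overline{X}}
\newcommand{\bk}{\bar{k}}
\newcommand{\bq}{\bar{q}}
\newcommand{\bA}{\bar{A}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Uniqueness of the Kerr-AdS metrics]{Uniqueness of the Riemannian Kerr-anti-de Sitter metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a toric Poincar\'e-Einstein metric on $\R^2\times S^2$ with locally conformally flat conformal infinity is a Kerr-anti-de Sitter metric. This is the Riemannian form of the Carter-Robinson theorem with negative cosmological constant. The symmetry hypothesis can be replaced by non-degeneracy, or by an open condition on the Weyl tensor. In particular, no other solutions with conformally flat infinity bifurcate from the Kerr-anti-de Sitter family.
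\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\bX$ is a compact, connected, oriented four-manifold with interior $X$ and boundary $M \neq \emptyset$. A {\em defining function} is a smooth function $\rho$ that is positive in $X$ and vanishes exactly to first order on $M$. We call a metric $g_+$ on $X$ {\em Poincar\'e-Einstein} if
\begin{align*}
Ric(g_+) = -3g_+
\end{align*}
and $\bg = \rho^2 g_+$ extends to a smooth metric on $\bX$. The conformal class of $\bg|_{TM}$ is the {\em conformal infinity} of $g_+$. (When this class is smooth, a $C^2$ compactification can always be improved to a smooth one \cite{CDLS}.)

After hyperbolic space and its quotients, the basic examples are the Riemannian {\em Kerr-anti-de Sitter} (Kerr-AdS) metrics \cite{Carter68,HHT}. For $m>0$ and $a \geq 0$ they are given by
\begin{align} \label{Kerr} \begin{split}
g_{m,a} &= U\Big( \frac{dr^2}{F} + \frac{d\theta^2}{G} \Big) + \frac{F}{U}\Big( d\tau - \frac{a\sin^2\theta}{1+a^2}\, d\phi \Big)^2 \\
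&\qquad + \frac{G \sin^2\theta}{U}\Big( a\, d\tau + \frac{r^2-a^2}{1+a^2}\, d\phi \Big)^2,
\end{split}
\end{align}
where
\begin{align*}
U = r^2 - a^2\cos^2\theta, \quad F = (r^2-a^2)(1+r^2) - 2mr, \quad G = 1+a^2\cos^2\theta.
\end{align*}
The polynomial $F$ has exactly one root $r_+ > a$, and this root is simple. With the appropriate periodicity in $(\tau,\phi)$, the region $r \geq r_+$ closes up to a complete metric on $\R^2 \times S^2$. It is Poincar\'e-Einstein with $\bX = D^2 \times S^2$, and its conformal infinity is locally conformally flat. For $a=0$ one recovers the AdS-Schwarzschild metrics of Hawking-Page \cite{HP}.

This paper concerns the uniqueness of these metrics, first in the presence of symmetry and then without it.

\subsection{Toric Poincar\'e-Einstein metrics}

We say that $g_+$ is {\em toric} if the torus $T^2$ acts smoothly and effectively on $\bX$, preserving $g_+$. This is the Riemannian counterpart of a stationary and axisymmetric space-time.

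When the cosmological constant vanishes, the theorem of Carter \cite{Carter71} and Robinson \cite{Robinson} singles out the Kerr family among stationary, axisymmetric, asymptotically flat vacuum black holes. Riemannian versions were proved by Kunduri-Lucietti \cite{KL} and by Aksteiner-Andersson-Dahl-Nilsson-Simon \cite{AADNS}; the Chen-Teo instanton \cite{CT} shows that in Riemannian signature the topology must be prescribed. Finding an analogue with negative cosmological constant is a long-standing problem. The classical proofs compare two solutions with the same boundary data, and they depend on the area of the orbits being a harmonic function on the orbit space. This fails once the Einstein constant is non-zero. Our main result solves the problem in Riemannian signature.

\begin{theorem} \label{MainThm}
Let $g_+$ be a Poincar\'e-Einstein metric on the interior of $\bX = D^2 \times S^2$. Assume \vskip.05in

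\noindent $(i)$ the conformal infinity of $g_+$ is locally conformally flat; \vskip.05in

\noindent $(ii)$ $g_+$ is toric. \vskip.05in

Then $g_+$ is isometric to a Kerr-AdS metric.
\end{theorem}

There is no hypothesis on the curvature, the size of the angular momentum, or the form of the action. Condition $(i)$ is the usual meaning of ``asymptotically anti-de Sitter,'' and without it there are infinite-dimensional families of solutions \cite{ACD,CDK}. We make no claim about the Lorentzian problem, where the eigenvalues studied below are complex and our maximum principles are not available.

The proof is based on an idea of Gursky-McKeown-Tyrrell \cite{GMT}. Regard the halves $W^{\pm}$ of the Weyl tensor of $g_+$ as trace-free endomorphisms of the bundles $\Lambda^{\pm}$ of self-dual and anti-self-dual two-forms, and define the {\em weighted Weyl tensors}
\begin{align} \label{Zdef}
Z^{\pm} = \rho^{-3} W^{\pm}.
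\end{align}
These are smooth on $\bX$. To prove their gap theorem for even metrics, the authors of \cite{GMT} combine a Weitzenb\"ock formula for $Z^{\pm}$ with the conformal factor $|Z|^{1/3}$, and the Fefferman-Graham expansion shows that the boundary terms coming from $Z^+$ and $Z^-$ cancel. A cancellation of the same kind occurs when the conformal infinity is locally conformally flat: $Z^+$ and $Z^-$ then have equal boundary values and opposite normal derivatives. We use this pointwise, as a boundary condition for the maximum principle.

\begin{definition}
We say that $g_+$ is of {\em positive type D} if at each point of $\bX$, and for both signs, the eigenvalues of $Z^{\pm}$ are $(2\mu^{\pm},-\mu^{\pm},-\mu^{\pm})$ with $\mu^{\pm}>0$.
\end{definition}

By Derdzi\'nski \cite{Derdzinski}, such a metric is locally conformally K\"ahler for both orientations. Theorem \ref{MainThm} is a consequence of the following gap theorem.

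\begin{theorem} \label{GapThm}
Let $(X,g_+)$ be a simply connected, toric Poincar\'e-Einstein four-manifold whose conformal infinity is connected and locally conformally flat. If $g_+$ is not hyperbolic, then
\begin{align*}
\chi(X) \geq 2,
\end{align*}
and equality holds precisely when $g_+$ is of positive type D.
\end{theorem}

In the proof, a cube root of the weighted Weyl curvature turns the orbit space into a non-positively curved, right-angled geodesic polygon with $\chi(X)+2$ corners. When there are four corners the polygon must be flat.

The closest earlier result is the recent work of Broder-Lafuente \cite{BL}, who prove uniqueness of $T^2$-invariant Einstein metrics on the closed manifolds $\mathbb{CP}^2$, $S^2\times S^2$ and $\mathbb{CP}^2 \sharp \overline{\mathbb{CP}}{}^2$. The interior identities of Section \ref{WFSec} are local and have versions for any Einstein constant, so they may well overlap with computations made in the closed case. What is specific to our setting is the conformal boundary, where neither half of the Weyl tensor satisfies a boundary condition by itself. Poincar\'e-Einstein metrics which are {\em assumed} to be conformally K\"ahler are studied by Li-Liu \cite{LL}.

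\subsection{Uniqueness without symmetry}

Every locally conformally flat structure on $S^1\times S^2$ admits a conformal $T^2$-action (see Section \ref{KerrSec}). In \cite{Anderson}, Anderson determined fillings of highly symmetric boundaries by extending their symmetries to the interior. However, boundary Killing fields do not always extend; see Delay \cite{Delay}. They do extend if $g_+$ is {\em non-degenerate}, meaning that $\Delta_L + 6$ has no $L^2$-kernel on symmetric two-tensors, where $\Delta_L$ is the Lichnerowicz Laplacian. This gives:

\begin{corollary} \label{NDCor}
A non-degenerate Poincar\'e-Einstein metric on the interior of $D^2\times S^2$ with locally conformally flat conformal infinity is isometric to a Kerr-AdS metric.
\end{corollary}

The symmetry can also be traded for a curvature condition. Wu \cite{Wu} and LeBrun \cite{LeBrun} showed that a closed Einstein four-manifold with $\det W^+>0$ is locally conformally K\"ahler, and Catino-Dameno \cite{CD} showed that it suffices for the largest eigenvalue of $W^+$ to be simple. Biquard-Gauduchon-LeBrun \cite{BGL} treated Ricci-flat gravitational instantons, where the boundary term in the relevant identity decays. For Poincar\'e-Einstein metrics it does not decay, but again the contributions of the two orientations cancel.

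\begin{theorem} \label{SimpleThm}
Let $(X,g_+)$ be a Poincar\'e-Einstein four-manifold with locally conformally flat conformal infinity. Suppose that the largest eigenvalues of $Z^+$ and of $Z^-$ are simple at every point of $\bX$. Then $g_+$ is of positive type D. If $\bX = D^2\times S^2$, it is isometric to a Kerr-AdS metric.
\end{theorem}

\begin{corollary} \label{LocalCor}
Fix $m>0$, $a \geq 0$ and a defining function $\rho$ on $\bX = D^2\times S^2$. If $g_+$ is Poincar\'e-Einstein with locally conformally flat conformal infinity, and $\rho^2 g_+$ is sufficiently close to $\rho^2 g_{m,a}$ in $C^3(\bX)$, then $g_+$ is isometric to a Kerr-AdS metric.
\end{corollary}

Near the AdS-Schwarzschild metrics of non-critical mass, local uniqueness follows from the linear analysis of Chru\'sciel-Delay-Klinger \cite{CDK}. Corollary \ref{LocalCor} covers all masses and angular momenta. In a different regime, Chang-Yang-Zhang \cite{CYZ} proved that the product $S^1\times S^2$ has only the hyperbolic filling when the circle is sufficiently long. Our results leave the following open:

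\begin{question}
Does Theorem \ref{MainThm} hold without assumption $(ii)$?
\end{question}

\subsection{Organization of the paper}

Section \ref{SESec} collects the structure equations of an Einstein four-manifold in an eigenframe of $W^+$. In Section \ref{WFSec} we specialize them to toric metrics and obtain Weitzenb\"ock formulas on the orbit space.

Sections \ref{ToricProof} and \ref{SimpleProof} contain the proofs of the results stated above. They rely on two facts about the conformal boundary, whose proofs are independent of those sections and are postponed. The first is the expansion of $Z^{\pm}$, given in Section \ref{ExpSec}. The second is the identification of metrics of positive type D, given in Section \ref{KerrSec}.

\section{The structure equations} \label{SESec}

The formulas in this section are standard, and go back to \cite{Derdzinski}. We derive them in order to fix the signs. Unless marked with a bar, norms and operators refer to $g_+$, and $\Delta = \dv \circ\, d$. Reversing the orientation gives the corresponding formulas for $W^-$.

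Let $\omega_1,\omega_2,\omega_3$ be a smooth local orthogonal frame of $\Lambda^+$ with $|\omega_i|^2=2$ and $W^+\omega_i = \lambda_i\omega_i$. On one-forms put $J_i\beta = *(\beta\wedge\omega_i)$. Then $J_i$ is an orthogonal complex structure and
\begin{align*}
\beta\wedge\beta'\wedge\omega_i = \langle J_i\beta,\beta'\rangle\, dv.
\end{align*}
After changing the sign of $\omega_2$ if necessary, $J_1J_2=J_3$. From now on $(i,j,l)$ is a cyclic permutation of $(1,2,3)$. Define one-forms $\sigma_i$ and $\alpha_i$ by
\begin{align*}
\nabla\omega_i = \sigma_l\otimes\omega_j - \sigma_j\otimes\omega_l, \qquad \sigma_i = J_i\alpha_i.
\end{align*}
Because $g_+$ is Einstein with scalar curvature $-12$, the curvature of $\Lambda^+$ is self-dual and is given by $W^+ - \mathrm{Id}$ (see \cite[Chapter 13]{Besse}):
\begin{align} \label{curv}
d\sigma_i + \sigma_j\wedge\sigma_l = (1-\lambda_i)\,\omega_i.
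\end{align}

\begin{lemma} \label{SELemma} In such a frame,
\begin{align}
d\omega_i &= (\alpha_j+\alpha_l)\wedge\omega_i, \label{S1} \\
\dv\alpha_i &= \langle\alpha_i,\alpha_j+\alpha_l\rangle - \langle\alpha_j,\alpha_l\rangle + 2(1-\lambda_i), \label{S2} \\
d\lambda_i &= (\lambda_j-\lambda_i)\,\alpha_l + (\lambda_l-\lambda_i)\,\alpha_j. \label{S3}
\end{align}
\end{lemma}

\begin{proof}
The quaternion relations give
\begin{align} \label{quat}
\sigma_l\wedge\omega_j = \alpha_l\wedge\omega_i, \qquad -\sigma_j\wedge\omega_l = \alpha_j\wedge\omega_i, \qquad \sigma_i\wedge\omega_i = *\alpha_i,
\end{align}
and the first two of these imply (\ref{S1}). Next,
\begin{align} \label{wedge} \begin{split}
d\sigma_i\wedge\omega_i &= d{*\alpha_i} + \sigma_i\wedge d\omega_i = \big(\dv\alpha_i - \langle\alpha_i,\alpha_j+\alpha_l\rangle\big)\,dv, \\
\sigma_j\wedge\sigma_l\wedge\omega_i &= \langle\alpha_j,\alpha_l\rangle\, dv,
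\end{split}
\end{align}
so (\ref{S2}) is the wedge product of (\ref{curv}) with $\omega_i$. Finally, the exterior derivative of (\ref{curv}) is
\begin{align*}
d\big((1-\lambda_i)\omega_i\big) = (1-\lambda_j)\,\sigma_l\wedge\omega_j - (1-\lambda_l)\,\sigma_j\wedge\omega_l.
\end{align*}
Since wedging with $\omega_i$ is injective on one-forms, (\ref{S3}) follows from (\ref{S1}) and (\ref{quat}).
\end{proof}

\section{Weitzenb\"ock formulas on the orbit space} \label{WFSec}

In this section $g_+$ is toric, $X$ is simply connected, and $M$ is connected. By averaging we choose an invariant metric $h$ in the conformal infinity. We take $\rho$ to be invariant and, near $M$, equal to the special defining function of $h$, so that
\begin{align} \label{normal}
\bg = d\rho^2 + h_\rho, \qquad h_\rho = h + O(\rho^2).
\end{align}

\subsection{The orbit space}

Let $B = \bX/T^2$. The set of points with non-trivial isotropy, or its image in $B$, is called the {\em axis}.

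\begin{lemma} \label{OrbitLemma}
$(i)$ $B$ is a polygon with $\chi(X)+2$ corners. One side is $M/T^2$, and the remaining sides make up the axis.

$(ii)$ An invariant function, obtained off the axis by evaluating a smooth function of two-planes in $T\bX$ on the tangent planes to the orbits, extends smoothly to $\bX$.

$(iii)$ A smooth invariant metric on $\bX$ induces a smooth metric on $B$. For this metric the sides in the axis are geodesics, and all corners are right angles.
\end{lemma}

\begin{proof}
The double of $\bX$ is closed and simply connected. By Orlik-Raymond \cite{OR}, its orbit space is a disk whose interior consists of free orbits, and whose boundary consists of arcs with circle isotropy separated by fixed points. The connected one-manifold $M/T^2$ cuts this disk into two homeomorphic pieces, so it is an arc joining two boundary points. There are $\chi(X)$ fixed points in $\bX$. None of them lies on $M$, since $T^2$ has no faithful representation on $\R^3$. This proves $(i)$.

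Near the axis the action is modelled on the standard action on $\mathbb{C}^2$, on $\mathbb{C}\times S^1\times\R$, or, at the boundary, on $\mathbb{C}\times S^1\times[0,\infty)$. Let $\Sigma$ be the surface on which the complex coordinates $z = x+iy$ are real and the $S^1$-coordinate, if there is one, is constant. Along $\Sigma$ the generator of the rotation of $z$ is $x\,\partial_y$. Hence the tangent planes to the free orbits extend to a smooth plane field along $\Sigma$, transverse to $\Sigma$. The reflections $x\mapsto -x$ of $\Sigma$ are induced by elements of $T^2$.

A function as in $(ii)$ is therefore smooth on $\Sigma$ and even in each $x$. By Whitney's theorem \cite{Whitney} it is a smooth function of the $|z|^2$ and the remaining coordinate. Likewise, the quotient metric is a smooth metric on $\Sigma$ for which the reflections are isometries, and this gives $(iii)$.
\end{proof}

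We write $B^{\circ}$ for the interior of $B$, and $I$ for the side $M/T^2$ without its endpoints.

For commuting Killing fields $\xi_1,\xi_2$ of an Einstein four-manifold, the two functions $*(\xi_1^\flat\wedge\xi_2^\flat\wedge d\xi_b^\flat)$ are constant (see the proof of \cite[Theorem 7.1.1]{Wald}, which does not depend on the signature). In our case they vanish on the axis, so the distribution orthogonal to the orbits is integrable. Thus over $B^\circ$ we can write
\begin{align} \label{block}
g_+ = g_B + H_{bc}\, d\phi^b d\phi^c,
\end{align}
where $g_B$ and $H$ are defined on $B^{\circ}$. Set
\begin{align*}
A = \sqrt{\det H}, \qquad L = d\log A.
\end{align*}
For a one-form $\beta$ on $B^\circ$ we have $\dv\beta = \dv_B\beta + \langle L,\beta\rangle$.

\subsection{The eigenvalues of $W^{\pm}$}

Let $v_B$ be the area form of $g_B$ and $v_T = A\,d\phi^1\wedge d\phi^2$, oriented so that
\begin{align*}
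\omega_3 = v_B + v_T
\end{align*}
is self-dual. The isometry $\iota:\phi\mapsto-\phi$ of (\ref{block}) preserves the orientation and fixes $\omega_3$. It acts by $-1$ on the $T^2$-invariant self-dual forms orthogonal to $\omega_3$. Hence $\omega_3$ is an eigenform of $W^+$. Call its eigenvalue $\lambda_3$, and write the three eigenvalues as
\begin{align} \label{kq}
\lambda_1 = \tfrac13 k + q, \qquad \lambda_2 = \tfrac13 k - q, \qquad \lambda_3 = -\tfrac23 k, \qquad q\geq 0.
\end{align}
Note that $|W^+|^2 = \frac23k^2+2q^2$. We also define
\begin{align} \label{KP}
K = A^{3/2}k, \qquad P = |L|^2 - 4 - \tfrac83 k,
\end{align}
and the weighted quantities
\begin{align*}
\bk = \rho^{-3}k, \qquad \bq = \rho^{-3}q, \qquad \bA = \rho^2 A.
\end{align*}
By Lemma \ref{OrbitLemma}, $\bk$ and $\bq^2$ are smooth on $\bX$. The function $K = \bA^{3/2}\bk$ is continuous on $B$, smooth on $B^\circ\cup I$, and zero on the axis. When both orientations are in use, these functions carry a superscript $\pm$.

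\begin{proposition} \label{WFProp}
On $B^\circ$ we have $P\geq0$ and
\begin{align}
\Delta_B K &= \tfrac34 PK - 6A^{3/2}q^2, \label{WK} \\
\Delta_B k + 3\langle L,dk\rangle + 12k &= -2k^2-6q^2. \label{Wk}
\end{align}
Where $k>0$, let $t=q/k$. Then
\begin{align} \label{Wlog}
\tfrac13\Delta_B\log k = \lambda_3 - 1 + (1-t^2)\big(2k+\tfrac34P\big).
\end{align}
Where also $q>0$,
\begin{align} \label{Wt}
\Delta_B\log t + \frac{2}{3t^2}\langle d\log K,d\log t\rangle = (t^2-1)\Big(6k+\frac{9t^2-1}{4t^2}P\Big).
\end{align}
\end{proposition}

\begin{proof}
By continuity it suffices to work on the union of $\{q>0\}$ and the interior of $\{q=0\}$, which is open and dense. There $\omega_3$ can locally be completed to a smooth $T^2$-invariant eigenframe, and Lemma \ref{SELemma} applies.

Since $\iota$ changes the signs of $\omega_1$ and $\omega_2$, the forms $\sigma_1,\sigma_2$ are vertical and $\sigma_3$ is horizontal. Now $J_1$ and $J_2$ exchange the vertical and horizontal spaces, while $J_3$ preserves them. So $\sigma_3$ and all the $\alpha_i$ are forms on $B^\circ$. From $d\omega_3 = L\wedge\omega_3$ and (\ref{S1}) we get $L = \alpha_1+\alpha_2$. The vertical part of (\ref{curv}) with $i=3$ reads $\sigma_1\wedge\sigma_2 = (1-\lambda_3)v_T$, and so by (\ref{wedge})
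\begin{align} \label{Gauss}
\langle\alpha_1,\alpha_2\rangle = 1-\lambda_3 = 1+\tfrac23k.
\end{align}
Let $s = \alpha_1-\alpha_2$. Then (\ref{Gauss}) says that $P=|s|^2$; in particular $P\geq0$.

Using (\ref{kq}) and (\ref{Gauss}), the equations (\ref{S2}) become
\begin{align} \label{divs} \begin{split}
\dv_B L &= 6-|L|^2, \qquad \dv_B\alpha_3 = 1+\tfrac23k, \\
\dv_B s &= \langle 2\alpha_3-L,s\rangle - 4q,
\end{split}
\end{align}
and the equations (\ref{S3}) become
\begin{align} \label{dkq}
dk = \tfrac32(qs-kL), \qquad dq = \tfrac12(ks-qL) - 2q\alpha_3.
\end{align}
It follows that $dK = \frac32A^{3/2}qs$ and
\begin{align*}
\dv_B(qs) = \tfrac12kP - \tfrac32q\langle L,s\rangle - 4q^2,
\end{align*}
which together give (\ref{WK}). By (\ref{divs}) and (\ref{KP}),
\begin{align*}
A^{-3/2}\Delta_BA^{3/2} = 9+\tfrac34|L|^2 = 12+2k+\tfrac34P,
\end{align*}
so (\ref{WK}) is equivalent to (\ref{Wk}).

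Suppose $k>0$. Then $d\log K = \frac32ts$, and (\ref{WK}) implies
\begin{align} \label{logK}
\Delta_B\log K = \tfrac34(1-3t^2)P - 6kt^2.
\end{align}
Subtracting $\frac32\dv_BL = 3-4k-\frac32P$ and dividing by three, we obtain (\ref{Wlog}).

Finally, if $q>0$ as well, (\ref{dkq}) gives
\begin{align*}
d\log t = L-2\alpha_3 + \tfrac13(t^{-2}-3)\,d\log K.
\end{align*}
By (\ref{divs}), $\dv_B(L-2\alpha_3) = -P-4k$. Taking the divergence and using (\ref{logK}), we find that the left-hand side of (\ref{Wt}) equals
\begin{align*}
-P-4k+\frac{(1-3t^2)^2}{4t^2}P - 2k(1-3t^2),
\end{align*}
and this factors as stated.
\end{proof}

\section{The proofs of Theorems \ref{MainThm} and \ref{GapThm} and their corollary} \label{ToricProof}

We say that two functions $f^{\pm}$ are {\em mirrored} if
\begin{align*}
f^+=f^- \quad\text{and}\quad \partial_\rho f^+ + \partial_\rho f^- = 0 \quad\text{on } M.
\end{align*}
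Smooth functions of mirrored pairs are again mirrored.

\begin{proof}[The proof of Theorem \ref{GapThm}]
We keep the notation of Section \ref{WFSec}. Conformal flatness of the boundary enters only through the next claim.

\begin{claim} \label{MClaim}
The pairs $\bk^{\pm}$ and $(\bq^{\pm})^2$ are mirrored, and so is $K^{\pm}$ along $I$. The functions $\rho^{-2}P^{\pm}$ are locally bounded on $B^\circ\cup I$.
\end{claim}

The main step is to show that $\lambda_3$ is negative and is the smallest eigenvalue:

\begin{proposition} \label{SignProp}
If $g_+$ is not hyperbolic, then $\bk^{\pm}>0$ and $t^{\pm}\leq1$ on all of $\bX$.
\end{proposition}

Granting these two statements for the moment, consider the compactification
\begin{align*}
(k^+k^-)^{1/3}g_+ = (\bk^+\bk^-)^{1/3}\bg.
\end{align*}
It is a smooth invariant metric on $\bX$, and it induces the metric $\gamma = (k^+k^-)^{1/3}g_B$ on $B$. By Claim \ref{MClaim}, $\partial_\rho(\bk^+\bk^-)=0$ on $M$. In view of (\ref{normal}), the side $M/T^2$ is therefore a geodesic of $\gamma$. By Lemma \ref{OrbitLemma}, $(B,\gamma)$ is a geodesic polygon with $\chi(X)+2$ right angles, and its Gauss curvature $\kappa_\gamma$ satisfies
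\begin{align} \label{GB}
\int_B\kappa_\gamma\,dv_\gamma = 2\pi - \frac{\pi}{2}\big(\chi(X)+2\big).
\end{align}

The surface $\phi=0$ in (\ref{block}) is fixed by $\iota$, hence totally geodesic. So the Gauss curvature of $g_B$ is a sectional curvature of $g_+$, namely
\begin{align*}
\kappa_B = \tfrac12(\lambda_3^++\lambda_3^-)-1.
\end{align*}
Using (\ref{Wlog}) for both orientations,
\begin{align*}
\kappa_\gamma\,dv_\gamma &= \Big(\kappa_B - \tfrac16\Delta_B\log(k^+k^-)\Big)\,v_B \\
&= -\frac12\sum_{\pm}\big(1-(t^{\pm})^2\big)\big(2k^{\pm}+\tfrac34P^{\pm}\big)\,v_B.
\end{align*}
Substituting into (\ref{GB}), we arrive at
\begin{align} \label{Euler}
\pi\big(\chi(X)-2\big) = \sum_{\pm}\int_{B^\circ}\big(1-(t^{\pm})^2\big)\big(2k^{\pm}+\tfrac34P^{\pm}\big)\,v_B.
\end{align}
Here $k^{\pm}>0$, $P^{\pm}\geq0$ and $0 \leq t^{\pm}\leq1$. Hence $\chi(X)\geq2$, with equality exactly when $t^+\equiv t^-\equiv1$. Since $\bk^{\pm}>0$, (\ref{kq}) shows that this last condition is equivalent to positive type D.
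\end{proof}

\begin{proof}[The proof of Proposition \ref{SignProp}]
We use the strong maximum principle and Hopf's boundary point lemma as stated in \cite[Lemma 3.4 and Theorem 3.5]{GT}. They require the operator to be locally uniformly elliptic with locally bounded coefficients, but they do not require continuity of the coefficients.

\smallskip
\noindent {\em Step 1: $K^{\pm}>0$ on $B^\circ\cup I$.} The metric $\rho^2g_B$ is smooth on $B^\circ\cup I$, and its Laplacian is $\bar\Delta_B = \rho^{-2}\Delta_B$. By (\ref{WK}),
\begin{align*}
\bar\Delta_BK^{\pm} - \tfrac34\rho^{-2}P^{\pm}K^{\pm}\leq0,
\end{align*}
where $\rho^{-2}P^{\pm}$ is non-negative and locally bounded. Let $K_0$ be the minimum of $\min\{K^+,K^-\}$ over $B$. Since $K^{\pm}=0$ on the axis, $K_0\leq0$.

Suppose one of the two functions, say $K^+$, takes the value $K_0$ in $B^\circ$. Then it is constant, so $K^+\equiv K_0=0$. Consequently $K^-\geq0$, and $K^-=\partial_\rho K^-=0$ on $I$ by Claim \ref{MClaim}. Hopf's lemma and the strong maximum principle force $K^-\equiv0$. Now (\ref{WK}) gives $q^{\pm}\equiv0$, so $g_+$ is hyperbolic, contrary to assumption.

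Thus $K^{\pm}>K_0$ in $B^\circ$. If $K_0$ were attained at a point of $I$, it would be attained there by both functions. Hopf's lemma would give $\partial_\rho K^+>0$ and $\partial_\rho K^->0$, contradicting Claim \ref{MClaim}. So $K_0$ is attained only on the axis, and therefore $K_0=0$.

\smallskip
\noindent {\em Step 2: $\bk^{\pm}>0$ on the axis.} Off the axis, let $\Pi$ be the orthogonal projection onto the tangent plane to the orbit, and let
\begin{align*}
\mathcal{L}f = \tr\big((\mathrm{Id}+2\Pi)\nabla^2f\big).
\end{align*}
Define $\bar{\mathcal{L}}$ in the same way using $\bg$. For invariant $f$ we have $\tr(\Pi\nabla^2f) = \langle L,df\rangle$, so $\mathcal{L}f = \Delta_Bf+3\langle L,df\rangle$. Thus (\ref{Wk}) implies $\mathcal{L}k+12k\leq0$. The conformal transformation law of the Hessian gives, again for invariant $f$,
\begin{align*}
\rho^{-2}\mathcal{L}f = \bar{\mathcal{L}}f - 6\rho^{-1}\langle d\rho,df\rangle_{\bg}.
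\end{align*}
With $f=\rho^3\bk$, the first order terms cancel:
\begin{align*}
\rho^{-5}(\mathcal{L}k+12k) = \bar{\mathcal{L}}\bk + \Big(3\rho^{-1}\bar{\mathcal{L}}\rho + 12\rho^{-2}\big(1-|d\rho|_{\bg}^2\big)\Big)\bk.
\end{align*}
By (\ref{normal}), $|d\rho|_{\bg}=1$ near $M$ and $\bar\nabla^2\rho=O(\rho)$, so the coefficient of $\bk$ is bounded. Since $\bk^{\pm}\geq0$ by Step 1, there is a constant $C>0$ such that
\begin{align} \label{super}
\bar{\mathcal{L}}\bk^{\pm} - C\bk^{\pm}\leq0
\end{align}
off the axis. At each point of the axis, define $\Pi$ to be any limit of the projections at nearby free points. As $\bk^{\pm}$ is smooth, (\ref{super}) then holds on all of $\bX$, and $\bar{\mathcal{L}}$ is uniformly elliptic with bounded coefficients.

The strong maximum principle gives $\bk^{\pm}>0$ in $X$. At a zero on $M$ both functions would vanish, and Hopf's lemma would once more contradict Claim \ref{MClaim}.

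\smallskip
\noindent {\em Step 3: $t^{\pm}\leq1$.} By Steps 1 and 2, the functions $(t^{\pm})^2 = (\bq^{\pm}/\bk^{\pm})^2$ are smooth on $\bX$, and they are mirrored.

We first evaluate them on the axis. Consider a point with circle isotropy, and an oriented orthonormal coframe in which the circle rotates the plane of $e^1,e^2$. The circle acts on $\Lambda^{\pm}$ by rotations about $e^{12}\pm e^{34}$, so $W^{\pm}$ is a multiple of the identity on the orthogonal complement of this form. A limit of tangent planes to the orbits is spanned by a vector in the rotated plane and a vector orthogonal to it. Hence the corresponding limit of $\omega_3$ lies in that complement, and $\lambda_3$ is a repeated eigenvalue. By (\ref{kq}) and continuity, $t^{\pm}=1$ on the whole axis.

Suppose that the maximum $t_0$ of $\max\{t^+,t^-\}$ exceeds $1$. The right-hand side of (\ref{Wt}) is strictly positive where $t>1$, so neither function takes the value $t_0$ in $B^\circ$. Hence both take it at some $p\in I$. After division by $\rho^2$, the operator on the left of (\ref{Wt}) is elliptic with smooth coefficients near $p$, because $K^{\pm}(p)>0$. Hopf's lemma gives $\partial_\rho t^+(p)<0$ and $\partial_\rho t^-(p)<0$, which is impossible for a mirrored pair.
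\end{proof}

\begin{proof}[The proof of Claim \ref{MClaim}]
Near $M$ and off the axis, let $n$ be the $h_\rho$-unit normal to the orbit inside the level set of $\rho$. The plane orthogonal to the orbit is spanned by $\partial_\rho$ and $n$. With the identification of Section \ref{ExpSec}, this means that
\begin{align*}
\bk^{\pm} = -\tfrac32Z^{\pm}(n,n), \qquad (\bq^{\pm})^2 = \tfrac12|Z^{\pm}|^2-\tfrac13(\bk^{\pm})^2.
\end{align*}
By (\ref{normal}), the $\rho$-derivatives of $h_\rho$, $n$ and $\bA$ vanish at $\rho=0$. Proposition \ref{ExpProp} now shows that $\bk^{\pm}$, $(\bq^{\pm})^2$ and $K^{\pm}$ are mirrored off the axis. For the first two pairs this extends to all of $M$ by smoothness. Finally, $L = d\log\bA-2\rho^{-1}d\rho$, so
\begin{align*}
P = -4\rho\,\partial_\rho\log\bA + \rho^2|d\log\bA|^2_{\bg} - \tfrac83\rho^3\bk = O(\rho^2)
\end{align*}
near each point of $I$.
\end{proof}

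\begin{proof}[The proof of Theorem \ref{MainThm}]
The manifold $X=\R^2\times S^2$ is simply connected but not contractible, so it carries no complete hyperbolic metric. Since $\chi(X)=2$, Theorem \ref{GapThm} shows that $g_+$ is of positive type D. Now apply Proposition \ref{KerrProp}.
\end{proof}

\begin{proof}[The proof of Corollary \ref{NDCor}]
We use a well-known gauge argument. By (\ref{deck}) below, the conformal infinity contains a metric $h$ with an effective isometric $T^2$-action. Let $\xi$ be one of its two $2\pi$-periodic generators. Extend $\xi$ to $\bX$ so that, in a collar where $\bg=d\rho^2+h_\rho$, it is independent of $\rho$. The terms of order less than three in the expansion of $h_\rho$ are locally determined by $h$. Hence $\mathcal{L}_\xi g_+$ (the Lie derivative) and its covariant derivatives are $O(\rho^3)$ in the norm of $g_+$.

Let $\mathcal{B} = \delta+\frac12d\tr$ be the Bianchi operator. For any vector field $\eta$ we have $\mathcal{B}(\mathcal{L}_\eta g_+) = (\nabla^*\nabla+3)\eta^\flat$. This operator is positive and has indicial radius $5/2$. By \cite[Theorem C and Proposition E]{Lee}, it is an isomorphism between the H\"older spaces of one-forms decaying like $\rho^w$, for $-1<w<4$. We can therefore find $\eta = O(\rho^3)$ such that $\zeta=\xi+\eta$ satisfies $\mathcal{B}(\mathcal{L}_\zeta g_+)=0$. The linearized Einstein equation then reads $(\Delta_L+6)\mathcal{L}_\zeta g_+=0$. Since $\mathcal{L}_\zeta g_+ = O(\rho^3)$ lies in $L^2$, non-degeneracy implies that $\zeta$ is a Killing field.

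Applying $\zeta$ to the identity $|d\log\rho|^2=1$ shows that $\zeta(\log\rho)$ is independent of $\rho$ in the collar. It is also $O(\rho^3)$, so it vanishes. Thus $\zeta$ preserves $\rho$ and commutes with $\nabla\log\rho=\rho\,\partial_\rho$. It follows that $\eta$ is independent of $\rho$ in the collar, and hence zero there.

So both generators extend to Killing fields that are smooth on $\bX$. These commute and have $2\pi$-periodic flows, because this is true on an open set. Thus $g_+$ is toric, and Theorem \ref{MainThm} applies.
\end{proof}

\section{The proof of Theorem \ref{SimpleThm} and its corollary} \label{SimpleProof}

\begin{proof}[The proof of Theorem \ref{SimpleThm}]
No symmetry is assumed here, and $\rho$ is the special defining function of any metric $h$ in the conformal infinity. Let $\lambda=\lambda_1>0$ be the largest eigenvalue of $W^+$. Its eigenform $\omega_1$ is locally smooth and unique up to sign, so the equation
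\begin{align} \label{Vdef}
d(\lambda^{2/3}\omega_1) = V\wedge\lambda^{2/3}\omega_1
\end{align}
defines a global one-form $V$. By (\ref{Zdef}) and the hypothesis, $\lambda^{2/3}\omega_1$ is smooth and non-degenerate up to $M$. Hence $V$ is smooth on $\bX$. The following inequality is a form of the identity used in \cite{Wu,LeBrun,CD}.

\begin{proposition} \label{WuProp}
$\dv(\lambda^{2/3}V)\geq\frac23\lambda^{-1/3}(\lambda_2-\lambda_3)^2$.
\end{proposition}

Let $V^{\pm}$ and $\bar\lambda^{\pm}=\rho^{-3}\lambda^{\pm}$ refer to the two orientations.

\begin{claim} \label{VClaim}
On $M$ we have $\bar\lambda^+=\bar\lambda^-$ and $V^+(\partial_\rho)+V^-(\partial_\rho)=0$.
\end{claim}

Integrate the inequality over $\{\rho\geq\epsilon\}$ and add the two orientations. The powers of $\epsilon$ in the boundary term cancel, and letting $\epsilon\to0$ gives
\begin{align*}
\frac23\sum_{\pm}\int_X(\lambda^{\pm})^{-1/3}(\lambda_2^{\pm}-\lambda_3^{\pm})^2\,dv \leq -\sum_{\pm}\oint_M(\bar\lambda^{\pm})^{2/3}\,V^{\pm}(\partial_\rho)\,dv_h = 0.
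\end{align*}
So $\lambda_2^{\pm}=\lambda_3^{\pm}$, and $g_+$ is of positive type D. The last assertion of the theorem follows from Proposition \ref{KerrProp}.
\end{proof}

\begin{proof}[The proof of Proposition \ref{WuProp}]
It suffices to work on the dense open set where smooth eigenframes exist. Let $b=\lambda-\lambda_2>0$ and $c=\lambda-\lambda_3>0$, so that $b+c=3\lambda$. By (\ref{S1}), $V=\alpha_2+\alpha_3+\frac23d\log\lambda$. By (\ref{S3}),
\begin{align*}
d\lambda &= -b\alpha_3-c\alpha_2, \\
db &= -2b\alpha_3-c\alpha_2+(c-b)\alpha_1, \\
dc &= -2c\alpha_2-b\alpha_3+(b-c)\alpha_1.
\end{align*}
Together with (\ref{S2}), these give
\begin{align*}
\Delta\lambda &= 2b|\alpha_3|^2+2c|\alpha_2|^2-3\lambda^2-6\lambda+(b-c)^2, \\
\dv(\alpha_2+\alpha_3) &= 2\langle\alpha_2,\alpha_3\rangle+2\lambda+4.
\end{align*}
Therefore
\begin{align*}
\lambda^{-2/3}\dv(\lambda^{2/3}V) &= \dv(\alpha_2+\alpha_3)+\frac{2}{3\lambda}\big(\Delta\lambda+\langle d\lambda,\alpha_2+\alpha_3\rangle\big)-\frac{2|d\lambda|^2}{9\lambda^2} \\
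&= \frac{2(b-c)^2}{3\lambda}+\frac{2bc}{9\lambda^2}|\alpha_2-\alpha_3|^2,
\end{align*}
and the last term is non-negative.
\end{proof}

\begin{proof}[The proof of Claim \ref{VClaim}]
A simple eigenvalue is a smooth function of the matrix, so the pair $\bar\lambda^{\pm}$ is mirrored by Proposition \ref{ExpProp}. Locally near $M$,
\begin{align*}
(\lambda^{\pm})^{2/3}\omega_1^{\pm} = (\bar\lambda^{\pm})^{2/3}\big(d\rho\wedge e^{\pm}\pm *_{h_\rho}e^{\pm}\big),
\end{align*}
where $e^{\pm}$ are $h_\rho$-unit one-forms, which we may choose equal to a common form $e$ at $\rho=0$. Let $e_2,e_3$ be an orthonormal basis of $\ker e$ with $(*_he)(e_2,e_3)=1$. At $\rho=0$ we have $\partial_\rho h_\rho=0$ and $\langle\partial_\rho e^{\pm},e\rangle=0$. Evaluating (\ref{Vdef}) on $(\partial_\rho,e_2,e_3)$ therefore gives
\begin{align*}
V^{\pm}(\partial_\rho) = \tfrac23\,\partial_\rho\log\bar\lambda^{\pm}\mp de(e_2,e_3),
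\end{align*}
and the sum of these two expressions is zero.
\end{proof}

\begin{proof}[The proof of Corollary \ref{LocalCor}]
The Kerr-AdS metrics are of positive type D, by (\ref{KerrWeyl}) below. We have $Z^{\pm}=\rho^{-1}W^{\pm}_{\bg}$, and $W_{\bg}$ vanishes on $M$. So among Poincar\'e-Einstein metrics, the eigenvalues of $Z^{\pm}$ depend continuously in $C^0(\bX)$ on $\bg\in C^3(\bX)$. Thus the hypothesis of Theorem \ref{SimpleThm} holds near $g_{m,a}$.
\end{proof}

\section{Expansions at a conformally flat boundary} \label{ExpSec}

Let $h$ represent the conformal infinity of a Poincar\'e-Einstein metric, and let $\rho$ be its special defining function. Near $M$ we have $\bg=d\rho^2+h_\rho$, with
\begin{align*}
h_\rho = h+\rho^2g^{(2)}+\rho^3g^{(3)}+O(\rho^4).
\end{align*}
Here $-g^{(2)}$ is the Schouten tensor of $h$, while $g^{(3)}$ is trace-free and divergence-free \cite{FG}. In this section and the next, $\nabla$ and $\varepsilon$ are the connection and volume form of $h$. Put
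\begin{align*}
S=-\tfrac32g^{(3)}, \qquad (\curl S)_{ij}=\varepsilon_i{}^{pl}\nabla_pS_{lj}.
\end{align*}
The tensor $\curl S$ is symmetric, since $S$ is trace-free and divergence-free.

The maps $v\mapsto\frac{1}{\sqrt2}(d\rho\wedge v^\flat\pm*_{h_\rho}v^\flat)$ identify $(TM,h_\rho)$ isometrically with $\Lambda^{\pm}$. In this way we regard both $Z^+$ and $Z^-$ as families of symmetric two-tensors on $M$.

\begin{proposition} \label{ExpProp}
If $h$ is locally conformally flat, then
\begin{align} \label{Zexp}
Z^{\pm}=S\pm\rho\,\curl S+O(\rho^2).
\end{align}
\end{proposition}

\begin{proof}
Let $C$ be the Cotton tensor of $h$ and $\overline{W}$ the Weyl tensor of $\bg$, and let the index $0$ stand for $\partial_\rho$. By \cite[Proposition 6.3]{GMT}, which builds on \cite[Chapter 5]{FG}, $\overline{W}$ vanishes on $M$ and
\begin{align*}
\overline{W}_{0i0j} &= -\tfrac32\rho\,g^{(3)}_{ij}-\rho^2\nabla^lC_{ijl}+O(\rho^3), \\
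\overline{W}_{0ijl} &= -\rho\,C_{ijl}+\tfrac32\rho^2\big(\nabla_lg^{(3)}_{ij}-\nabla_jg^{(3)}_{il}\big)+O(\rho^3).
\end{align*}
As endomorphisms, $Z^{\pm}=\rho^{-1}\overline{W}{}^{\pm}$. So in any oriented $\bg$-orthonormal frame $\partial_\rho,e_1,e_2,e_3$,
\begin{align*}
Z^{\pm}(e_1,e_1)=\rho^{-1}\big(\overline{W}_{0101}\pm\overline{W}_{0123}\big).
\end{align*}
When $C=0$ this equals $S_{11}\pm\rho(\nabla_2S_{31}-\nabla_3S_{21})+O(\rho^2)$, and (\ref{Zexp}) follows by polarization.
\end{proof}

\section{A characterization of the Kerr-AdS metrics} \label{KerrSec}

By a theorem of Kuiper \cite{Kuiper}, a closed, locally conformally flat three-manifold with infinite abelian fundamental group is conformally covered by $\R^3$ or by the round cylinder $\R\times S^2$. Conformal transformations of the cylinder are isometries. Hence every locally conformally flat structure on $S^1\times S^2$ is the quotient of the cylinder by a map
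\begin{align} \label{deck}
\psi(\tau,x)=(\tau+\ell,Rx), \qquad \ell>0,\quad R\in SO(3).
\end{align}
The translations in $\tau$ and the rotations about an axis of $R$ induce an effective action of a two-torus on the quotient.

We next record the boundary data of (\ref{Kerr}). The defining function $1/r$ gives the boundary metric
\begin{align} \label{ha} \begin{split}
h_a &= \frac{d\theta^2}{G}+\Big(d\tau-\frac{a\sin^2\theta}{1+a^2}\,d\phi\Big)^2+\frac{G\sin^2\theta}{(1+a^2)^2}\,d\phi^2 \\
&= \frac{G}{1+a^2}\big(d\tau^2+d\Theta^2+\sin^2\Theta\,d\Phi^2\big),
\end{split}
\end{align}
where $\Phi=\phi-a\tau$ and $\tan\Theta=(1+a^2)^{-1/2}\tan\theta$. The one-form
\begin{align*}
\vartheta=d\tau-\frac{a\sin^2\theta}{1+a^2}\,d\phi
\end{align*}
is $h_a$-dual to a unit Killing field, which in the coordinates $(\tau,\Theta,\Phi)$ is $\partial_\tau-a\partial_\Phi$. The curvature of $g_{m,a}$ is classical (see \cite{Carter68}): $W^{\pm}$ has a double eigenvalue, and for a suitable orientation its simple eigenvalue is
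\begin{align} \label{KerrWeyl}
\frac{2m}{(r\mp a\cos\theta)^3},
\end{align}
with eigenform the component of $dr\wedge\vartheta$ in $\Lambda^{\pm}$. Thus, relative to $h_a$, the tensor $S$ has eigenvalues $(2m,-m,-m)$, and its simple eigenspace is spanned by $\partial_\tau-a\partial_\Phi$.

\begin{proposition} \label{KerrProp}
Let $g_+$ be a Poincar\'e-Einstein metric on the interior of $D^2\times S^2$ with locally conformally flat conformal infinity. If $g_+$ is of positive type D, then it is isometric to a Kerr-AdS metric.
\end{proposition}

The proof recovers $g^{(3)}$ from a conformal Killing field of the boundary. For positive cosmological constant and Lorentzian signature, this description of Kerr-like data is due to Mars-Paetz-Senovilla-Simon \cite{MPSS}.

\begin{proof}
Replacing $h$ by $e^{2w}h$ multiplies the endomorphism $S=Z^{\pm}|_M$ by $e^{-3w}$. We may therefore choose $h$ so that
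\begin{align*}
S=3e^\flat\otimes e^\flat-h,
\end{align*}
where $e$ is a unit vector field, defined up to sign.

We claim that $e$ is a Killing field. The equation $\dv S=0$ gives $\dv e=0$ and $\nabla_ee=0$. Since $Z^+$ has a double eigenvalue for every $\rho$, (\ref{Zexp}) and first order perturbation theory show that the restriction of $\curl S$ to $e^\perp$ is a multiple of $h$. For $v,v'\perp e$ we compute
\begin{align*}
(\curl S)(v,v')=3\langle\nabla_{e\times v}\,e,v'\rangle.
\end{align*}
Thus on $e^\perp$ the endomorphism $\nabla e$ is a multiple of the rotation $v\mapsto e\times v$. It follows that $\nabla e$ is skew-symmetric, as claimed.

Lift $e$ to a conformal Killing field on $\R\times S^2\cong\R^3\setminus\{0\}$. It is invariant under $\psi^2$, which acts as a linear similarity of ratio $e^{2\ell}$. A conformal Killing field on $\R^3 \setminus \{0\}$ is the sum of a constant, a linear and a quadratic field, and invariance forces the first and the last to vanish. So $e$ is the sum of $c\,\partial_\tau$ and an infinitesimal rotation of $S^2$. As $e$ has no zeros, $c\neq0$, and we may take $c>0$. Since $\psi$ preserves $\partial_\tau$, we have $\psi_*e=e$ rather than $-e$. Hence we can choose polar coordinates $(\Theta,\Phi)$ on $S^2$ in which
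\begin{align*}
e=c\,(\partial_\tau-a\partial_\Phi), \qquad a\geq0,
\end{align*}
and $\psi$ is a translation in $(\tau,\Phi)$.

The metrics $h$ and $h_a$ are conformal, and comparing the lengths of $e$ gives $h_a=c^2h$. Set $m=c^{-3}$. The translation $\psi$ acts isometrically on the region of (\ref{Kerr}) where $r$ is large and $\tau\in\R$. The quotient is a Poincar\'e-Einstein end with boundary $M$. It has the same boundary metric $h_a$ as $g_+$, and the same tensor $g^{(3)}$.

Biquard's unique continuation theorem \cite{Biquard} states that two Poincar\'e-Einstein ends with the same boundary metric and the same $g^{(3)}$ are isometric near the boundary. So a non-empty open subset of $(X,g_+)$ is isometric to an open subset of the complete manifold $(\R^2\times S^2,g_{m,a})$. Both manifolds are complete and simply connected, and they are real analytic because they are Einstein \cite[Theorem 5.26]{Besse}. An isometry between connected open subsets of two such manifolds extends to a global isometry \cite[Corollary VI.6.4]{KN}.
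\end{proof}

\end{document}
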